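\documentclass[12pt,a4paper]{article}
\usepackage[margin=6em]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{exam*}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\ft}{\mathfrak{t}}
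\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\Lot}{\otimes^{\mathrm{L}}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}

\title{Derived equivalences for quantised Coulomb branches\\ of arbitrary gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the wall-crossing bimodules of the extended Braverman--Finkelberg--Nakajima category induce derived equivalences for every connected reductive gauge group, every matter representation and every ring of coefficients. It follows that two quantisations of a Coulomb branch whose masses differ by a cocharacter are derived equivalent, provided that the masses avoid finitely many explicit hyperplanes. Neither a symplectic resolution nor finite global dimension is assumed.
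\end{abstract}

\section*{Introduction}

\subsection*{Quantised Coulomb branches}
Let $G$ be a connected complex reductive group and $\bfN$ a finite-dimensional representation of $G$. Suppose that the action extends to a connected reductive group $\tilde G$ in which $G$ is normal, with quotient a torus $T_{\mathrm f}$, the \emph{flavour torus}. We assume that some central cocharacter of $\tilde G$ acts on $\bfN$ with weight one; this can be arranged by replacing $\tilde G$ with $\tilde G\times\C^\times$. Braverman, Finkelberg and Nakajima~\cite{BFN} attach to these data an affine Poisson variety, the \emph{Coulomb branch}, and a family of quantisations $A_m$ indexed by the \emph{masses} $m\in\ff=\operatorname{Lie}T_{\mathrm f}$. Among these algebras are the generalised Weyl algebras attached to Kleinian singularities of type $A$, the hypertoric enveloping algebras and the truncated shifted Yangians.

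Webster~\cite{We1} realised the quantised Coulomb branch, up to Morita equivalence, as an endomorphism algebra in the \emph{extended BFN category} $\hA$. The objects of $\hA$ are the chambers of a periodic hyperplane arrangement on a real Cartan subalgebra of $\tilde G$. The category has an integral form, which is linear over a polynomial ring $\bfk$ over $\Z$ whose variables are the masses and the quantisation parameter $\hbar$. For $\ph\in\ff_\R$, let $\hA_\ph$ be the full subcategory of chambers which meet the fibre over $\ph$. For quiver gauge theories, these subcategories give the cylindrical KLRW algebras~\cite{We3}. The category $\hA_\ph$ changes only when $\ph$ crosses a wall of a periodic arrangement on $\ff_\R$; we call $\ph$ \emph{generic} if it lies on no wall. The morphisms from $\hA_\ph$ to $\hA_{\ph'}$ form the \emph{wall-crossing bimodule} $\widehat B_{\ph',\ph}$.

Webster~\cite{We2} identified the corresponding derived functors with the wall-crossing equivalences of a symplectic resolution. His proof uses quantisation in positive characteristic. It requires that the partial resolution defined by the flavour torus be smooth, and that the ground field have characteristic zero or large characteristic. The first hypothesis is restrictive: in Dynkin types $D$ and $E$, the examples of~\cite{We3} have only minuscule framings. The second is expected in~\cite{We3} to be unnecessary. This leaves the question of whether wall-crossing is a derived equivalence for an arbitrary gauge theory. We show that it is.

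\subsection*{Derived equivalences}
Let $R$ be any commutative $\bfk$-algebra. Write $\rmD(-)$ for the derived category of modules, and let
\[
	T_{\ph'\leftarrow\ph}\colon\rmD(\hA_\ph\otimes_\bfk R)\longrightarrow\rmD(\hA_{\ph'}\otimes_\bfk R)
\]
be the derived tensor product with $\widehat B_{\ph',\ph}\otimes_\bfk R$.

\begin{theointro}\label{theo:A}
For all generic $\ph,\ph'\in\ff_\R$, the functor $T_{\ph'\leftarrow\ph}$ is an equivalence. If $\ph''$ is generic and no wall separates $\ph'$ from both $\ph$ and $\ph''$, then composition of morphisms gives an isomorphism $T_{\ph''\leftarrow\ph'}\circ T_{\ph'\leftarrow\ph}\cong T_{\ph''\leftarrow\ph}$.
\end{theointro}

The masses, the value of $\hbar$ and the characteristic are arbitrary. The relations in the theorem are those of the Deligne groupoid, that is, of the fundamental groupoid of the complement of the complexified walls~\cite{Sa}. For the algebras $A_m$ themselves, we obtain the following.

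\begin{theointro}\label{theo:B}
There is a finite union $\Sigma\subset\ff$ of affine hyperplanes, given by~\eqref{equa:Sigma}, with the following property. If $m,m'\in\ff\setminus\Sigma$ and $m-m'\in X_*(T_{\mathrm f})$, then the translation bimodule induces an equivalence $\rmD(A_m)\cong\rmD(A_{m'})$.
\end{theointro}

For conical symplectic resolutions, equivalences of this kind follow from the localisation theorems of~\cite{BPW,MN}. Without a resolution, they were established by Losev for rational Cherednik algebras and symplectic reflection algebras~\cite{Lo1,Lo2}, and by Liu for trigonometric double affine Hecke algebras~\cite{Liu}, which correspond to adjoint matter. The results of Losev and Liu hold at all parameters, but they concern algebras of finite global dimension. As far as we know, no result covering arbitrary $(G,\bfN)$ was available.

\begin{exam*}
Let $\tilde G=(\C^\times)^2$ act on $\C^r\oplus\C^s$ through its two coordinates, with $r\ge2$ and $s\ge1$, and let $G$ be the diagonal subgroup. Then $A_m$ is the generalised Weyl algebra of the polynomial $x^r(x-m)^s$. It has infinite global dimension for every $m$, and it has a non-zero finite-dimensional module if and only if $m\in\Z\setminus\{0\}$, see~\cite{Ho}. The existence of such a module is a derived invariant, so $\Sigma$ cannot be omitted from Theorem~\ref{theo:B}.
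\end{exam*}

\subsection*{Strategy of the proof}
We work with an axiomatic class of categories attached to hyperplane arrangements. The proof has four steps.
\begin{enumerate}
\item Each face $F$ of the arrangement has a local category, formed by the chambers around $F$. Representable modules remain projective on restriction to it (Lemma~\ref{lemm:gate}).
\item The local categories assemble into a cellular complex, which is exact by convexity (Theorem~\ref{theo:cell}). It shows that wall-crossing bimodules are perfect in the finite case, and it computes their tensor products. This step replaces the hypothesis of finite global dimension.
\item For a central arrangement, a perfect pairing between antipodal chambers shows that the antipodal wall-crossing bimodule is tilting (Proposition~\ref{prop:antipode}).
\item By (i), the crossing of a single wall is induced from antipodal crossings for local categories (Proposition~\ref{prop:simple}). By (ii), every wall-crossing is a composite of these.
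\end{enumerate}
The pairing in (iii) is that of Liu~\cite[\S4.3]{Liu}, and our axioms abstract the basis theorems of~\cite{We1} and~\cite[\S3.3]{Liu}. Treating an antipodal wall-crossing as a duality goes back to~\cite{BL,Lo1}. The complex in (ii) is related to the resolutions of Opdam--Solleveld for affine Hecke algebras~\cite{OS}, and its exactness is proved by the method of cellular resolutions of Bayer--Sturmfels~\cite{BS}.

\subsection*{Organisation}
Section~\ref{sec:prel} fixes the notation for arrangements and tilting bimodules. Section~\ref{sec:cat} introduces chamber categories, and Section~\ref{sec:cell} constructs the cellular resolution. The derived equivalences for chamber categories are proved in Section~\ref{sec:equiv}. Section~\ref{sec:coulomb} applies them to Coulomb branches.

\section{Reminder on arrangements and tilting bimodules}\label{sec:prel}

\subsection{Faces and gates}
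Let $E$ be a euclidean affine space and $\cH$ a locally finite set of hyperplanes of $E$, with finitely many directions. Faces are relatively open, and we write $F\le F'$ if $F\subseteq\overline{F'}$. The open faces are the \emph{chambers}. The number $d(C,C')$ of hyperplanes separating two chambers is also the length of a shortest gallery between them. A \emph{polyhedron of $\cH$} is an intersection, with non-empty interior, of closed half-spaces bounded by members of $\cH$. It is a union of faces, and it is defined by finitely many inequalities.

For a face $F$, let $\cH_F$ be the set of hyperplanes containing $F$, and let $\st(F)$ be the set of chambers $D\ge F$. We identify $\st(F)$ with the set of chambers of $\cH_F$. The \emph{gate} $F\circ C$ of a chamber $C$ is the element of $\st(F)$ lying on the same side as $C$ of every member of $\cH_F$. It contains $x+t(y-x)$ for $x\in F$, $y\in C$ and small $t>0$. Counting hyperplanes gives
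\begin{equation}\label{equa:gate}
	d(C,D)=d(C,F\circ C)+d(F\circ C,D)\qquad\text{for }D\in\st(F).
\end{equation}

Let $W$ be a discrete reflection group on $E$ which preserves $\cH$ and whose mirrors belong to $\cH$. Fix a closed alcove $\Delta$ of $W$. Every face is conjugate to a unique face contained in $\Delta$. The stabiliser $W_F$ of a face $F$ is finite, fixes $F$ pointwise, and is generated by the reflections in the mirrors containing $F$.

\subsection{Levels}
Let $\pi\colon E\to P$ be a $W$-invariant affine surjection, and put $E_\ph=\pi^{-1}(\ph)$. A \emph{wall} is a hyperplane of $P$ of the form $\pi(X)$, where $X$ is an intersection of members of $\cH$. We assume that the set $\cH_\pi$ of walls is locally finite. A point of $P$ is \emph{generic} if it lies on no wall.

\begin{lemm}\label{lemm:levels}
The following statements hold.
\begin{enumerate}
\item The image of a face under $\pi$ is either open or contained in a wall.
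\item If $Q$ is a polyhedron of $\cH$, then $\pi(Q)$ is an intersection of closed half-spaces bounded by walls.
\item For generic $\ph$, a chamber $C$ meets $E_\ph$ if and only if $\overline C$ does. This condition depends only on the chamber of $\cH_\pi$ containing $\ph$.
\item If a polyhedron $Q$ of $\cH$ meets $E_\ph$, then the poset of faces contained in $Q$ and meeting $E_\ph$ has a contractible order complex.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) Join the affine span of the face to $E$ by a chain of intersections of members of $\cH$, with dimensions increasing by one. If the first term does not map onto $P$, then some term maps onto a hyperplane.

(ii) The set $\pi(Q)$ is a convex polyhedron with non-empty interior. By (i), its generic points are interior points. Hence each of its facets lies in a wall.

(iii) This follows from (ii), since $\pi(C)$ is the interior of $\pi(\overline C)$.

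(iv) Give the poset the topology whose open sets are the upper sets, and consider the map from $Q\cap E_\ph$ which sends a point to its face. The preimage of $\{F'\;;\;F'\ge F\}$ is cut out by the open half-spaces of $\cH$ containing $F$. It is therefore open, convex and non-empty. By McCord's theorem~\cite{McC}, the map is a weak homotopy equivalence, and the order complex has the homotopy type of the convex set $Q\cap E_\ph$.
\end{proof}

\subsection{Tilting bimodules}
Let $\bfk$ be a commutative ring. A module over a small $\bfk$-linear category is a covariant linear functor to $\bfk$-modules, and a right module is a contravariant one. Let $B(C,D)$ be a bimodule, contravariant in $C\in\cC$ and covariant in $D\in\cC'$. We call $B$ \emph{left tilting} if each $B(C,-)$ is a perfect $\cC'$-module and the natural maps
\[
	\cC(C_1,C)\longrightarrow\RHom_{\cC'}\bigl(B(C,-),B(C_1,-)\bigr)
\]
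are quasi-isomorphisms. We call $B$ \emph{right tilting} if it is left tilting for the opposite categories. The following lemma is standard, compare~\cite{Ri}.

\begin{lemm}\label{lemm:tilting}
Suppose that $\cC$, $\cC'$ and $B$ are flat over $\bfk$, and that $B$ is left and right tilting. Then, for every commutative $\bfk$-algebra $R$, the derived tensor product with $B\otimes_\bfk R$ is an equivalence $\rmD(\cC\otimes_\bfk R)\to\rmD(\cC'\otimes_\bfk R)$.
\end{lemm}
\begin{proof}
By flatness, a finite resolution of $B(C,-)$ or $B(-,D)$ by finitely generated projective modules remains a resolution after base change. Moreover, $\RHom$ out of a perfect module commutes with derived base change. We may thus assume $R=\bfk$.

The functor preserves direct sums and sends the representable modules fully faithfully to the compact objects $B(C,-)$. Hence it is fully faithful. Since $B$ is right tilting, $\cC'(D,-)\cong\RHom_{\cC^{\mathrm{op}}}(B(-,D),B)$. As $B(-,D)$ is perfect, this object lies in the thick subcategory generated by the objects $\RHom_{\cC^{\mathrm{op}}}(\cC(-,C),B)=B(C,-)$. The functor is therefore essentially surjective.
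\end{proof}

\section{Chamber categories}\label{sec:cat}

\subsection{Definition}
Let $S$ be a commutative domain with an action of $W$, and let $\K$ be its field of fractions. Let $\bfk\subseteq S^W$ be a subring over which $S$ is flat. Suppose given an element $\nu_h\in\K^\times$ for each open half-space $h$ bounded by a member of $\cH$, with $\nu_{wh}=w(\nu_h)$ for $w\in W$. For chambers $C,C'$, put
\[
	\nu(C,C')=\prod_{h\supseteq C',\ h\not\supseteq C}\nu_h.
\]
We have $\nu(C,C'')=\nu(C,C')\,\nu(C',C'')$ whenever $d(C,C'')=d(C,C')+d(C',C'')$.

We write elements of the skew group ring $\K\rtimes W$ as $a=\sum_w a_ww$ with $a_w\in\K$. When $a$ is regarded as a morphism from $C$ to $C'$, the term $a_ww$ is given the degree $d(wC,C')$, and $\deg a$ is the largest degree of a non-zero term. We call $a$ \emph{monic with leading element $w$} if
\[
	a=\nu(wC,C')\,w+(\text{terms of degree}<d(wC,C')).
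\]

\begin{defi}\label{defi:cat}
A \emph{chamber category} $\cA$ has the chambers of $\cH$ as objects, and additive subgroups $\cA(C,C')\subseteq\K\rtimes W$ as sets of morphisms, composed by multiplication. We require that $S\subseteq\cA(C,C)$, that $w\in\cA(C,wC)$ for $w\in W$, and that the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item If $a\in\cA(C,C')$ and $\deg a\le d(wC,C')$, then $a_w\in S\,\nu(wC,C')$.
\item There is a monic element $\tau(C,C')\in\cA(C,C')$ with leading element $1$, supported on the subgroup generated by the reflections in the mirrors which separate $C$ from $C'$.
\end{enumerate}
\end{defi}

Fix a chamber category $\cA$. The element $\tau(wC,C')\,w\in\cA(C,C')$ is monic with leading element $w$.

\begin{lemm}\label{lemm:monic}
The following statements hold.
\begin{enumerate}
\item For composable morphisms, $\deg(ba)\le\deg b+\deg a$. Let $a\in\cA(C,C')$ and $b\in\cA(C',C'')$ be monic with leading elements $w$ and $y$, and put $n=\deg a+\deg b$. If $d(ywC,C'')=n$, then $ba$ is monic with leading element $yw$. Otherwise $\deg(ba)<n$.
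\item Let $(b_w)_{w\in W}$ be monic elements of $\cA(C,C')$, where $b_w$ has leading element $w$. They form a basis of $\cA(C,C')$ as a left and as a right $S$-module, and those of degree $\le n$ span the morphisms of degree $\le n$.
\end{enumerate}
\end{lemm}
\begin{proof}
Part (i) follows from the inequality $d(ywC,C'')\le d(ywC,yC')+d(yC',C'')$ and from the multiplicativity of $\nu$ in the case of equality. For (ii), independence follows by looking at the terms of top degree. By (A1), the terms of top degree of any morphism can be cancelled by a left or right $S$-linear combination of the $b_w$. We conclude by induction on the degree.
\end{proof}

In particular, $\cA$ is $\bfk$-linear and flat over $\bfk$. The anti-automorphism $fw\mapsto w^{-1}f$ of $\K\rtimes W$ identifies $\cA^{\mathrm{op}}$ with a chamber category, for which the factors $\nu_h$ of opposite half-spaces are exchanged. Every statement below therefore has a version for right modules.

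For generic $\ph\in P$, let $\cA_\ph$ be the full subcategory of chambers meeting $E_\ph$. Its set of objects is $W$-stable. Let $B_{\ph',\ph}$ be the bimodule $\cA(C,D)$ with $C\in\cA_\ph$ and $D\in\cA_{\ph'}$.

\subsection{Local categories}
For a face $F$, let $\cA_F\subseteq\cA$ be the subcategory whose objects are $\st(F)$ and whose morphisms are those supported on $W_F$. A hyperplane separating two chambers of $\st(F)$ contains $F$. Hence $\cA_F$ is a chamber category for $(\cH_F,W_F)$. If $F\le F'$, then $\cA_{F'}\subseteq\cA_F$. If $\ph$ is generic and $F$ meets $E_\ph$, then $\cA_F\subseteq\cA_\ph$ by Lemma~\ref{lemm:levels}(iii).

Choose representatives for the cosets in $W_F\backslash W$. Given a chamber $C$ and a representative $w$, put
\[
	g_w=\tau(wC,F\circ wC)\,w\in\cA(C,F\circ wC).
\]

\begin{lemm}\label{lemm:gate}
The map $(b_w)\mapsto\sum_w b_wg_w$ is an isomorphism of $\cA_F$-modules
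\[
	\bigoplus_{w\in W_F\backslash W}\cA_F(F\circ wC,-)\xrightarrow{\ \sim\ }\cA(C,-)|_{\cA_F}.
\]
Moreover, $\deg\sum_w b_wg_w=\max_w(\deg b_w+\deg g_w)$.
\end{lemm}
\begin{proof}
Let $D\in\st(F)$. The elements $\tau(y(F\circ wC),D)\,y$ for $y\in W_F$ form a monic basis of $\cA_F(F\circ wC,D)$. We have $y(F\circ wC)=F\circ ywC$. By~\eqref{equa:gate} and Lemma~\ref{lemm:monic}(i), the product of this basis element with $g_w$ is monic with leading element $yw$, and the degrees add. We conclude by Lemma~\ref{lemm:monic}(ii).
\end{proof}

\section{Cellular resolution}\label{sec:cell}

\subsection{The complex}
Fix a generic $\ph\in P$. For a module $M$ and a right module $M'$ over $\cA_\ph$, put
\[
	\cK_j(M',M)=\bigoplus_{F_0<\dots<F_j}M'\otimes_{\cA_{F_j}}M,
\]
where the sum runs over the chains of faces which are contained in $\Delta$ and meet $E_\ph$. The differential is the alternating sum of the maps which omit one face. Omitting $F_i$ for $i<j$ acts as the identity on the tensor product. Omitting $F_j$ acts by the map induced by $\cA_{F_j}\subseteq\cA_{F_{j-1}}$.

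\begin{theo}\label{theo:cell}
Let $C,C''$ be any two chambers. For $u\in W$, let $Q_u$ be the smallest polyhedron of $\cH$ containing $uC$ and $C''$. Suppose that every $Q_u$ meets $E_\ph$. Then composition of morphisms gives a quasi-isomorphism
\[
	\cK_\bullet\bigl(\cA(-,C''),\cA(C,-)\bigr)\longrightarrow\cA(C,C'').
\]
\end{theo}
\begin{proof}
Put $M=\cA(C,-)$ and $M'=\cA(-,C'')$. Filter $M'\otimes_{\cA_F}M$ by letting the $n$-th step be spanned by the tensors $b\otimes a$ with $\deg b+\deg a\le n$. Filter $\cA(C,C'')$ by degree. The augmented complex is then a filtered complex of left $S$-modules. The filtration is exhaustive and bounded below, so it suffices to prove that the associated graded complex is exact.

\emph{Step 1: a basis.} For $u\in W$ and a face $\tilde F$, let $X(u,\tilde F)$ be the finite set of hyperplanes which have $uC$ and $C''$ on one side and $\tilde F$ strictly on the other. Counting hyperplanes gives
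\[
	n(u,\tilde F):=d(uC,\tilde F\circ uC)+d(\tilde F\circ uC,C'')=d(uC,C'')+2\,\#X(u,\tilde F).
\]
If $\tilde F\le\tilde F'$, then $X(u,\tilde F)\subseteq X(u,\tilde F')$.

Let $F\subseteq\Delta$ be a face meeting $E_\ph$. By Lemma~\ref{lemm:gate},
\[
	M'\otimes_{\cA_F}M=\bigoplus_{w\in W_F\backslash W}\cA(F\circ wC,C'')\otimes g_w,
\]
and the filtration on the summand indexed by $w$ is the degree filtration shifted by $\deg g_w$. For $u,v\in W$ and $D\in\st(F)$, consider the tensor
\[
	x(u,v,D)=\tau(vD,C'')\,v\otimes\tau(v^{-1}uC,D)\,v^{-1}u\in M'(D)\otimes M(D).
\]
The tensors $x(vw,v,F\circ wC)$, with $v\in W$ and $w$ a coset representative, form a left $S$-basis adapted to the filtration. The rule $(v,w)\mapsto(u,\tilde F)=(vw,vF)$ is a bijection onto the set of pairs formed by an element of $W$ and a conjugate of $F$. We write $e(u,\tilde F)$ for the class of the corresponding basis vector in the associated graded module. It has degree $n(u,\tilde F)$.

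\emph{Step 2: the differential.} Put $n=d(uC,vD)+d(vD,C'')$. We claim that the class of $x(u,v,D)$ in degree $n$ is $e(u,vF)$ if $n=n(u,vF)$, and is zero otherwise. Write $v^{-1}u=yw$, with $y\in W_F$ and $w$ a representative, and put $D_0=F\circ wC$. The second factor of $x(u,v,D)$ and the morphism $\tau(yD_0,D)\,y\,g_w$ are both monic with leading element $yw$. Modulo degrees $<n$, we therefore have
\[
	x(u,v,D)\equiv\tau(vD,C'')\,v\,\tau(yD_0,D)\,y\otimes g_w.
\]
Since $vyD_0=vF\circ uC$, the claim follows from Lemma~\ref{lemm:monic}(i).

Apply this to the basis vectors attached to a face $F'\ge F$. The graded map induced by $\cA_{F'}\subseteq\cA_F$ sends $e(u,vF')$ to $e(u,vF)$ if $X(u,vF')=X(u,vF)$, and to zero otherwise. In the same way, the graded augmentation sends $e(u,\tilde F)$ to the class of $\tau(uC,C'')\,u$ if $X(u,\tilde F)=\emptyset$, and to zero otherwise.

Every chain of faces meeting $E_\ph$ is conjugate to a unique chain in $\Delta$, and its stabiliser is that of its largest face. Consequently, the associated graded complex of $\cK_\bullet(M',M)$ is
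\[
	\bigoplus_{u\in W}\ \bigoplus_{X}\ S\otimes_\Z Z_\bullet(u,X),
\]
where $X$ runs over the finite sets of hyperplanes not separating $uC$ from $C''$. Here $Z_j(u,X)$ is the free abelian group on all the chains $\tilde F_0<\dots<\tilde F_j$ of faces meeting $E_\ph$ such that $X(u,\tilde F_j)=X$. Its differential is the simplicial one, with the terms that violate this condition set to zero.

\emph{Step 3: convexity.} Fix $u$. The faces $\tilde F$ with $X(u,\tilde F)\subseteq X$ are those contained in the polyhedron obtained from $Q_u$ by dropping the inequalities indexed by $X$. This polyhedron contains $Q_u$, so it meets $E_\ph$. By Lemma~\ref{lemm:levels}(iv), the simplicial chain complex $Z_\bullet(u,\subseteq X)$ of its faces meeting $E_\ph$ has homology $\Z$ in degree $0$ only.

For $X=\emptyset$, this says that $Z_\bullet(u,\emptyset)$ resolves $\Z$. For $X\neq\emptyset$, the quotient $Z_\bullet(u,\subseteq X)/Z_\bullet(u,\emptyset)$ is acyclic. It has a finite filtration whose subquotients are the $Z_\bullet(u,Y)$ for $\emptyset\neq Y\subseteq X$. By induction on $\#X$, the complex $Z_\bullet(u,X)$ is acyclic. All these complexes are bounded complexes of free abelian groups, so the conclusions persist after tensoring with $S$. The augmented graded complex is therefore exact.
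\end{proof}

\subsection{Consequences}

\begin{coro}\label{coro:perfect}
For every chamber $C$, the $\cA_\ph$-module $M=\cA(C,-)$ has the bounded projective resolution $\cK_\bullet(\cA_\ph,M)$. If $\cH$ is finite, then $M$ is perfect.
\end{coro}
\begin{proof}
If $C''\in\cA_\ph$, then $Q_u\supseteq C''$ meets $E_\ph$. Thus the complex resolves $M$ by Theorem~\ref{theo:cell}. Its length is at most $\dim E$. By Lemma~\ref{lemm:gate}, each $\cA_\ph\otimes_{\cA_F}M$ is the direct sum of the representable modules $\cA_\ph(F\circ wC,-)$. If $\cH$ is finite, then so is $W$, and all the sums are finite.
\end{proof}

\begin{coro}\label{coro:compo}
Let $\ph,\ph',\ph''$ be generic, and suppose that no wall separates $\ph'$ from both $\ph$ and $\ph''$. Then composition gives a quasi-isomorphism
\[
	B_{\ph'',\ph'}\Lot_{\cA_{\ph'}}B_{\ph',\ph}\longrightarrow B_{\ph'',\ph}.
\]
\end{coro}
\begin{proof}
Let $C\in\cA_\ph$ and $C''\in\cA_{\ph''}$. By Corollary~\ref{coro:perfect}, the value of the left-hand side at $(C,C'')$ is the complex $\cK_\bullet(\cA(-,C''),\cA(C,-))$ formed at the level $\ph'$. Each $\pi(Q_u)$ contains $\ph$ and $\ph''$, so it contains $\ph'$ by Lemma~\ref{lemm:levels}(ii). Theorem~\ref{theo:cell} applies.
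\end{proof}

\section{Derived equivalences}\label{sec:equiv}
This section is devoted to the following result.

\begin{theo}\label{theo:main}
Let $\cA$ be a chamber category, $R$ a commutative $\bfk$-algebra, and $\ph,\ph'\in P$ generic points. The derived tensor product with $B_{\ph',\ph}\otimes_\bfk R$ is an equivalence
\[
	\rmD(\cA_\ph\otimes_\bfk R)\longrightarrow\rmD(\cA_{\ph'}\otimes_\bfk R).
\]
\end{theo}

\subsection{Antipodal wall-crossing}
In this subsection, suppose that all the hyperplanes of $\cH$ pass through a point $x$, that $P=\R$, and that $\pi(x)=0$. Then $\cH$ and $W$ are finite, and $\pm1$ are generic. Let $-C$ be the image of a chamber $C$ under the point reflection at $x$. This operation commutes with $W$ and exchanges the objects of $\cA_1$ and $\cA_{-1}$. With $r=\#\cH$, we have $d(C,D)+d(D,-C)=r$ for all $C$ and $D$.

Every morphism has degree at most $r$. By (A1), we obtain a homomorphism of $S$-bimodules
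\[
	\tr\colon\cA(C,-C)\longrightarrow S,\qquad a\longmapsto a_1/\nu(C,-C).
\]

\begin{lemm}\label{lemm:pairing}
The map $a\mapsto(b\mapsto\tr(ba))$ is an isomorphism
\[
	\cA(C,D)\xrightarrow{\ \sim\ }\Hom_S(\cA(D,-C),S),
\]
natural in $D$. Here $\Hom_S$ refers to the left $S$-module structure.
\end{lemm}
\begin{proof}
The map is natural in $D$ and right $S$-linear. Take the right basis $p_w=\tau(wC,D)\,w$ of $\cA(C,D)$ and the left basis $q_y=\tau(y^{-1}D,-C)\,y^{-1}$ of $\cA(D,-C)$. Their degrees are $d(wC,D)$ and $r-d(yC,D)$. By Lemma~\ref{lemm:monic}(i), $\tr(q_wp_w)=1$, and $\tr(q_yp_w)=0$ whenever $y\neq w$ and $d(wC,D)\le d(yC,D)$. The matrix of the pairing is thus unitriangular.
\end{proof}

\begin{prop}\label{prop:antipode}
The bimodule $B_{1,-1}$ is left tilting.
\end{prop}
\begin{proof}
Let $C,C_1\in\cA_{-1}$. The $\cA_1$-module $\cA(C,-)$ is perfect by Corollary~\ref{coro:perfect}. By Lemma~\ref{lemm:pairing}, the $\cA_1$-module $\cA(C_1,-)$ is $\Hom_S(\cA_1(-,-C_1),S)$. The $S$-modules $\cA(D,-C_1)$ are free, so this $\Hom$ agrees with its derived functor. Since $-C_1$ is an object of $\cA_1$, adjunction gives
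\[
	\RHom_{\cA_1}\bigl(\cA(C,-),\cA(C_1,-)\bigr)\cong\RHom_S\bigl(\cA(C,-C_1),S\bigr)=\Hom_S\bigl(\cA(C,-C_1),S\bigr).
\]
Under this identification, the natural map from $\cA(C_1,C)$ is $a\mapsto(b\mapsto\tr(ba))$. It is an isomorphism by Lemma~\ref{lemm:pairing}.
\end{proof}

\subsection{Simple wall-crossing}
We return to an arbitrary chamber category.

\begin{prop}\label{prop:simple}
If the generic points $\ph$ and $\ph'$ lie in adjacent chambers of $\cH_\pi$, then $B_{\ph',\ph}$ is left and right tilting.
\end{prop}
\begin{proof}
Passing to $\cA^{\mathrm{op}}$ and exchanging $\ph$ and $\ph'$, we see that it suffices to prove that $B_{\ph',\ph}$ is left tilting. Let $\ell$ be an affine equation of the separating wall, with $\ell(\ph)<0<\ell(\ph')$. Choose a point $\ph_0$ in the closures of both chambers which lies on no other wall. Fix $C\in\cA_\ph$. If $C$ also belongs to $\cA_{\ph'}$, then $B_{\ph',\ph}(C,-)$ is representable, and the required properties follow from the Yoneda lemma. Assume from now on that $C\notin\cA_{\ph'}$.

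By Lemma~\ref{lemm:levels}(ii), there is a point $x\in\overline C$ above $\ph_0$. Let $F$ be the face containing $x$. If $\pi(F)$ were open, it would meet the chamber of $\ph'$, and $C$ would belong to $\cA_{\ph'}$ by Lemma~\ref{lemm:levels}(iii). Hence $\pi(F)$ lies in a wall through $\ph_0$, that is, $\ell\circ\pi$ vanishes on $F$.

The chamber category $\cA_F$ and the function $\ell\circ\pi$ satisfy the hypotheses of the previous subsection. Let $\cA_F^\pm$ be its subcategories at the levels $\pm1$. Their objects are the chambers of $\st(F)$ on which $\pm\ell\circ\pi$ takes a positive value.

Let $D$ be any chamber containing a point $y$ with $\ell(\pi(y))>0$. For small $t>0$, the point $x+t(y-x)$ lies in $F\circ D$ and projects into the chamber of $\ph'$. The same argument applies with the opposite sign. We conclude that $\cA_F^+\subseteq\cA_{\ph'}$, that $C\in\cA_F^-$, and that
\begin{equation}\label{equa:sides}
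	F\circ D\in\cA_F^+\ \text{ for }D\in\cA_{\ph'},\qquad F\circ C_1\in\cA_F^-\ \text{ for }C_1\in\cA_\ph.
\end{equation}

For $C'\in\cA_F^-$, let $M_{C'}$ be the $\cA_F^+$-module $\cA_F(C',-)$. Let $D\in\cA_{\ph'}$. By the right-hand version of Lemma~\ref{lemm:gate},
\[
	\cA(-,D)|_{\cA_F}\cong\bigoplus_{w\in W_F\backslash W}\cA_F(-,F\circ wD).
\]
By~\eqref{equa:sides}, the summands restrict to representable right $\cA_F^+$-modules. Therefore
\[
	\cA(-,D)\Lot_{\cA_F^+}M_C\cong\bigoplus_w\cA_F(C,F\circ wD)\cong\cA(C,D),
\]
and the composite is given by composition of morphisms. In other words,
\[
	B_{\ph',\ph}(C,-)\cong\cA_{\ph'}\Lot_{\cA_F^+}M_C.
\]
This module is perfect, because $M_C$ is perfect by Proposition~\ref{prop:antipode}.

Now let $C_1\in\cA_\ph$. By Lemma~\ref{lemm:gate} and~\eqref{equa:sides}, the restriction of $B_{\ph',\ph}(C_1,-)$ to $\cA_F^+$ is $\bigoplus_wM_{F\circ wC_1}$. Using adjunction, the compactness of $M_C$ and Proposition~\ref{prop:antipode}, we obtain
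\begin{align*}
	\RHom_{\cA_{\ph'}}\bigl(B_{\ph',\ph}(C,-),B_{\ph',\ph}(C_1,-)\bigr)
	&\cong\bigoplus_w\RHom_{\cA_F^+}(M_C,M_{F\circ wC_1})\\
	&\cong\bigoplus_w\cA_F(F\circ wC_1,C)\cong\cA(C_1,C).
\end{align*}
In this chain, an element $\sum_wb_wg_w\in\cA(C_1,C)$ corresponds to precomposition with $\sum_wb_wg_w$. The isomorphism is thus inverse to the natural map.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}
Choose generic points $\ph=\ph_0,\ph_1,\dots,\ph_n=\ph'$ in the successive chambers of a minimal gallery of $\cH_\pi$. No wall separates $\ph_i$ from both $\ph_0$ and $\ph_{i+1}$. By Corollary~\ref{coro:compo}, the bimodule $B_{\ph',\ph}$ is the derived tensor product of the $B_{\ph_{i+1},\ph_i}$. All the categories and bimodules are flat over $\bfk$, so this remains true after base change to $R$. Each factor induces an equivalence by Proposition~\ref{prop:simple} and Lemma~\ref{lemm:tilting}. \qed

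\subsection{Extension of the group}
Suppose that $W$ is normal in a group $\hW$, and that the actions on $E$ and $S$ extend to $\hW$. Assume that $\hW$ preserves $\cH$ and $\pi$, fixes $\bfk$ pointwise, and satisfies $\omega\,\cA(C,C')\,\omega^{-1}=\cA(\omega C,\omega C')$ for $\omega\in\hW$. Define a category $\hA$, with the same objects as $\cA$, by
\begin{equation}\label{equa:ext}
	\hA(C,C')=\bigoplus_{\omega\in W\backslash\hW}\cA(\omega C,C')\,\omega=\bigoplus_{\omega\in\hW/W}\omega\,\cA(C,\omega^{-1}C')\subseteq\K\rtimes\hW.
\end{equation}
Define $\hA_\ph$ and $\widehat B_{\ph',\ph}$ as before.

\begin{prop}\label{prop:ext}
Corollary~\ref{coro:compo} and Theorem~\ref{theo:main} hold for $\hA$.
\end{prop}
\begin{proof}
The objects of $\cA_\ph$ are permuted by $\hW$. By the second expression in~\eqref{equa:ext}, the functor $\Ind=\hA_\ph\otimes_{\cA_\ph}-$ is exact, and $\Ind\cA(C,-)=\hA(C,-)$ for every chamber $C$. Hence
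\[
	\hA(-,C'')\Lot_{\hA_{\ph'}}\hA(C,-)\cong\bigoplus_\omega\omega\,\cA(-,\omega^{-1}C'')\Lot_{\cA_{\ph'}}\cA(C,-),
\]
and Corollary~\ref{coro:compo} carries over. In the situation of Proposition~\ref{prop:simple}, the module $\widehat B_{\ph',\ph}(C,-)$ is induced from a perfect module, so it is perfect. By adjunction and the first expression in~\eqref{equa:ext},
\[
	\RHom_{\hA_{\ph'}}\bigl(\hA(C,-),\hA(C_1,-)\bigr)\cong\bigoplus_\omega\RHom_{\cA_{\ph'}}\bigl(\cA(C,-),\cA(\omega C_1,-)\bigr)\cong\hA(C_1,C).
\]
Thus $\widehat B_{\ph',\ph}$ is left tilting, and by symmetry right tilting. The proof of Theorem~\ref{theo:main} now applies to $\hA$.
\end{proof}

\section{Coulomb branches}\label{sec:coulomb}

\subsection{The extended BFN category}
Let $T\subseteq\tilde T$ be maximal tori of $G$ and $\tilde G$, with Lie algebras $\ft\subseteq\tilde\ft$. Let $z\in X_*(\tilde T)$ be a central cocharacter of weight one on $\bfN$. Put $E=\tilde\ft_\R$ and $P=\ff_\R$, and let $\pi\colon E\to P$ be the projection. We consider two families of affine functions on $E$:
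\begin{itemize}
\item the \emph{affine roots} $\beta=\alpha+n$, where $\alpha$ is a root of $G$ and $n\in\Z$;
\item the \emph{matter functions} $\mu=\chi+n+\frac12$, where $\chi$ is a weight of $\tilde T$ on $\bfN$ and $n\in\Z$. The multiplicity of $\chi$ in $\bfN$ is denoted by $r_\mu$.
\end{itemize}
Let $\cH$ be the set of their zero loci. Since $\chi(z)=1$ and $\alpha(z)=0$, distinct matter functions define distinct hyperplanes, and none of these is a root hyperplane.

Let $W$ be the group generated by the reflections $s_\beta$, and let $\hW=W_G\ltimes X_*(T)$, where $W_G$ is the Weyl group of $G$. Each wall in $P$ has an equation which is a linear combination of affine roots and matter functions, with coefficients taken from a finite list of integer vectors. Thus $\cH_\pi$ is locally finite. It is stable under $X_*(T_{\mathrm f})$.

Let $L$ be the lattice of affine functions on $E$ which take integer values on $z/2+X_*(\tilde T)$. It contains the affine roots and the matter functions. Put $S=\Sym_\Z L$, and denote by $\hbar\in S$ the constant function $1\in L$. Let $\bfk\subseteq S$ be the subring generated by the elements of $L$ which factor through $\pi$. Then $S$ is a polynomial ring over $\bfk$, and $\hW$ acts $\bfk$-linearly on it. Evaluating linear parts at $z$ shows that each matter function is a prime element of $S$ which divides no affine root.

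Put $\nu_{\{\mu>0\}}=\mu^{r_\mu}$, $\nu_{\{\mu<0\}}=1$ and $\nu_{\{\beta>0\}}=\beta^{-1}$. Then $\nu(C,C')=\fd(C,C')/\fe(C,C')$, where
\[
	\fd(C,C')=\prod_{\mu(C)<0<\mu(C')}\mu^{r_\mu},\qquad\fe(C,C')=\prod_{\beta(C)<0<\beta(C')}\beta.
\]
Let $\cA$ be the additive subcategory of operators in $\K\rtimes W$ generated by $S\subseteq\cA(C,C)$, by the elements $w\in\cA(C,wC)$, and by the following morphisms between adjacent chambers $C$ and $C'$:
\begin{itemize}
\item the polynomial $\fd(C,C')$, if they are separated by a matter hyperplane;
\item the Demazure operator $\partial_\beta=\beta^{-1}(1-s_\beta)$, if $\beta(C)<0<\beta(C')$. In this case $C'=s_\beta C$.
\end{itemize}
These generators are permuted under conjugation by $\hW$, and we define $\hA$ by~\eqref{equa:ext}. Let $o$ be the chamber in the fundamental alcove whose closure contains the origin.

We use two results of Webster~\cite[\S3]{We1}, recalled in~\cite[\S2]{We2}. First, the extended BFN category over $\C$, with $\hbar$ and the masses as variables, has a faithful polynomial representation whose image is $\hA\otimes_\Z\C$. Second, the Iwahori algebra $\End_{\hA}(o)\otimes_\Z\C$ is Morita equivalent over $\bfk\otimes_\Z\C$ to the quantised Coulomb branch algebra of~\cite{BFN}. We normalise the loop weights symmetrically, as in~\cite{BFN}. Other normalisations amount to a translation along $z$, and the side of a matter hyperplane which carries the factor $\mu^{r_\mu}$ plays no role below.

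For $m\in\ff$, evaluation at $m$ defines a homomorphism $\bfk\to\C$ sending $\hbar$ to $1$. We indicate base change along it by a superscript $m$. Thus $S^m$ is the ring of polynomial functions on the fibre of $\tilde\ft\to\ff$ over $m$, and $A_m$ is Morita equivalent to $\End_{\hA^m}(o)$.

\subsection{Basis theorem}
Over $\C$, the following proposition is essentially the basis theorem of~\cite{We1}. We give a proof over $\Z$, using divisibility conditions of the kind considered in~\cite{GKV}.

\begin{prop}\label{prop:basis}
The category $\cA$ is a chamber category.
\end{prop}
\begin{proof}
The generator attached to a pair of adjacent chambers is monic with leading element $1$. The proof of Lemma~\ref{lemm:monic}(i) does not use the axioms. Hence the product of these generators along a minimal gallery satisfies (A2).

We turn to (A1). Let $S'$ be the localisation of $S$ at the affine roots. Every $a\in\cA(C,C')$ satisfies
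\begin{equation}\label{equa:div}
	a_w\in\fd(wC,C')\,S'\qquad\text{for all }w\in W.
\end{equation}
Indeed, this holds for the generators, and it is preserved by composition because $\fd(C_1,C_3)$ divides $\fd(C_1,C_2)\,\fd(C_2,C_3)$.

Moreover, $a$ lies in the nil-Hecke ring $\bigoplus_{y\in W}S\,\partial_y$, where $\partial_y$ is the product of the simple Demazure operators along a reduced word for $y$; see~\cite[\S11.1]{Ku}. This is a ring over $\Z$, because of the braid relations and the identities $\partial_\beta^2=0$ and $\partial_\beta f=\partial_\beta(f)+s_\beta(f)\partial_\beta$. It contains $W$, since $s_\beta=1-\beta\partial_\beta$. Multiplying $a$ on both sides by elements of $W$, we may assume that $C$ and $C'$ lie in the fundamental alcove. Then $\partial_y$ is supported on the elements $\le y$ in the Bruhat order, and its coefficient at $y$ is $\pm\fe(yC,C')^{-1}$.

We claim that $y\mapsto d(yC,C')$ is strictly increasing for the Bruhat order. It suffices to consider $y<sy$ with $s$ a reflection. The mirror of $s$ then separates $syC$ from $C'$. Take a minimal gallery from $syC$ to $C'$, and reflect the part which precedes the crossing of this mirror. After removing a repeated chamber, we obtain a shorter gallery from $yC$ to $C'$. This proves the claim.

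Now suppose that $\deg a\le d(wC,C')$. By the claim, $a_y=0$ for all $y>w$. By triangularity, no $\partial_y$ with $y>w$ occurs in $a$. Hence $\fe(wC,C')\,a_w\in S$. By~\eqref{equa:div}, this element lies in $S\cap\fd(wC,C')S'$. The intersection equals $\fd(wC,C')S$, because the matter functions are primes which divide no affine root. This proves (A1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:A}]
Combine Propositions~\ref{prop:basis} and~\ref{prop:ext}. The composition law survives base change to $R$ by flatness over $\bfk$.
\end{proof}

\subsection{Morita equivalence with the quantised Coulomb branch}
A \emph{circuit} is a primitive integer vector $c=(c_\chi)$, indexed by the distinct weights of $\tilde T$ on $\bfN$, such that $\sum c_\chi\chi$ vanishes on $\ft$, and whose support is minimal among the non-zero vectors with this property. There are finitely many circuits. For each of them, write $\sum c_\chi\chi=\psi_c\circ\pi$ with $\psi_c\in\ff^*$, and put $\|c\|=\sum|c_\chi|$. Choose $\kappa>0$ such that every point of $\ft_\R$ is congruent modulo $X_*(T)$ to a point at which $|\chi|<\kappa$ for all the weights $\chi$. Define
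\begin{equation}\label{equa:Sigma}
	\Sigma=\bigcup_{c\;;\;\psi_c\neq0}\Bigl\{m\in\ff\;;\;\psi_c(m)\in\tfrac12\Z,\ |\psi_c(m)|<\kappa\|c\|\Bigr\}.
\end{equation}
Fix a generic $\epsilon\in\ff_\R$, so small that $o$ meets $E_\epsilon$ and that $|\psi_c(\epsilon)|<\frac12$ for all circuits $c$. The next proof is a lattice point argument, as in the abelian case~\cite{MVdB}.

\begin{prop}\label{prop:morita}
If $m\notin\Sigma$, then evaluation at $o$ is an equivalence from $\hA^m_\epsilon$-modules to $\End_{\hA^m}(o)$-modules.
\end{prop}
\begin{proof}
Let $C\in\hA_\epsilon$. Let $J\subseteq S^m$ be the ideal of functions whose image in $\End_{\hA^m}(C)$ is a sum of morphisms factoring through $o$. We must show that $1\in J$.

For adjacent chambers separated by a root hyperplane, $1=\beta\partial_\beta+s_\beta$ is a morphism between them. Composing along a minimal gallery, we obtain $\fd(C,C')\in\cA(C,C')$ for all chambers $C'$. For $\gamma\in X_*(T)$, the chamber $o+\gamma$ is isomorphic to $o$ in $\hA_\epsilon$. Hence $J$ contains
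\[
	\fd(C,o+\gamma)\,\fd(o+\gamma,C)=\prod\mu^{r_\mu},
\]
where the product runs over the matter hyperplanes separating $C$ from the point $\gamma$.

Let $p\in\tilde\ft$ lie over $m$, and let $I$ be the set of matter functions vanishing at $p$. Each weight of $\bfN$ is the linear part of at most one element of $I$. Let $\sigma_\mu$ be the sign of $\mu$ on $C$. By the Nullstellensatz, it suffices to find, for each $p$, an element $\gamma\in X_*(T)$ with $\sigma_\mu\mu(\gamma)>0$ for all $\mu\in I$. By the choice of $\kappa$, it is enough to solve the inequalities
\[
	\sigma_\mu\,\mu(y)\ge\kappa\quad(\mu\in I),\qquad y\in\ft_\R.
\]

Suppose that they have no solution. By the Farkas lemma, there are numbers $\lambda_\mu\ge0$ such that $\sum\lambda_\mu\sigma_\mu\mu$ is constant on $\ft_\R$, with value less than $\kappa\sum\lambda_\mu$. We may take $\lambda$ on an extreme ray of the cone defined by the first two conditions. After scaling, $c=(\lambda_\mu\sigma_\mu)$ is then a circuit, and
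\[
	\sum_{\mu\in I}\lambda_\mu\sigma_\mu\,\mu=\psi_c\circ\pi+b,\qquad b\in\tfrac12\Z,\quad b<\kappa\|c\|.
\]
Evaluation at $p$ gives $\psi_c(m)=-b$. Evaluation at a point of $C\cap E_\epsilon$ gives $\psi_c(\epsilon)+b>0$. These two relations show that $\psi_c\neq0$, and the second shows that $b\ge0$. Thus $m\in\Sigma$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:B}}
Put $\delta=m-m'$ and lift it to $\tilde\delta\in X_*(\tilde T)$. Translation by $\tilde\delta$ preserves $L$, the affine roots and the matter functions with their multiplicities. It normalises $W$ and $\hW$. It therefore defines an automorphism of $\hA$, which specialises to an isomorphism $\hA^{m'}_\epsilon\cong\hA^m_{\epsilon+\delta}$ sending $o$ to $o+\tilde\delta$. In particular, $\End_{\hA^m}(o+\tilde\delta)\cong\End_{\hA^{m'}}(o)$. The \emph{translation bimodule} is $\hA^m(o,o+\tilde\delta)$, viewed as an $(\End_{\hA^{m'}}(o),\End_{\hA^m}(o))$-bimodule.

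Apply Proposition~\ref{prop:morita} to $m$ and $m'$, and Theorem~\ref{theo:A} to the generic points $\epsilon$ and $\epsilon+\delta$. We obtain equivalences
\[
	\rmD\bigl(\End_{\hA^m}(o)\bigr)\cong\rmD(\hA^m_\epsilon)\xrightarrow{\ T_{\epsilon+\delta\leftarrow\epsilon}\ }\rmD(\hA^m_{\epsilon+\delta})\cong\rmD\bigl(\End_{\hA^{m'}}(o)\bigr).
\]
Their composite is the derived tensor product with the translation bimodule. The algebras at the two ends are Morita equivalent to $A_m$ and $A_{m'}$. \qed

\begin{rema}
The proof of Proposition~\ref{prop:basis} also applies to the finite arrangement of the linear hyperplanes $\alpha=0$ and $\chi=0$, with $W=W_G$. Theorem~\ref{theo:main} then gives derived equivalences for the linear analogues of the categories $\hA_\ph$, which are Webster's Steinberg categories~\cite[\S2]{We1}. For quivers, these are the weighted KLR algebras of~\cite{We4}, and $\ph$ is the weighting.
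\end{rema}

\begin{rema}
We do not claim that the set $\Sigma$ is minimal. Nor do we identify the categories at $\hbar=0$ with coherent sheaves on partial resolutions of the Coulomb branch. Such an identification is proved in~\cite{We2} when the partial resolution is smooth, and it is not used here.
\end{rema}

\begin{thebibliography}{99}
\bibitem{BS} D.~Bayer and B.~Sturmfels, \emph{Cellular resolutions of monomial modules}, J. Reine Angew. Math. \textbf{502} (1998).
\bibitem{BL} R.~Bezrukavnikov and I.~Losev, \emph{Etingof's conjecture for quantized quiver varieties}, Invent. Math. \textbf{223} (2021).
\bibitem{BPW} T.~Braden, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions I: local and global structure}, Ast\'erisque \textbf{384} (2016).
\bibitem{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).
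\bibitem{GKV} V.~Ginzburg, M.~Kapranov and E.~Vasserot, \emph{Residue construction of Hecke algebras}, Adv. Math. \textbf{128} (1997).
\bibitem{Ho} T.~J.~Hodges, \emph{Noncommutative deformations of type-$A$ Kleinian singularities}, J. Algebra \textbf{161} (1993).
\bibitem{Ku} S.~Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. \textbf{204}, Birkh\"auser, 2002.
\bibitem{Liu} W.~Liu, \emph{Derived equivalences for trigonometric double affine Hecke algebras}, arXiv preprint, 2022.
\bibitem{Lo1} I.~Losev, \emph{Derived equivalences for rational Cherednik algebras}, Duke Math. J. \textbf{166} (2017).
\bibitem{Lo2} I.~Losev, \emph{Derived equivalences for symplectic reflection algebras}, arXiv:1704.05144.
\bibitem{McC} M.~C.~McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. \textbf{33} (1966).
\bibitem{MN} K.~McGerty and T.~Nevins, \emph{Derived equivalence for quantum symplectic resolutions}, arXiv:1108.6267.
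\bibitem{MVdB} I.~Musson and M.~Van den Bergh, \emph{Invariants under tori of rings of differential operators and related topics}, Mem. Amer. Math. Soc. \textbf{136} (1998).
\bibitem{OS} E.~Opdam and M.~Solleveld, \emph{Homological algebra for affine Hecke algebras}, Adv. Math. \textbf{220} (2009).
\bibitem{Ri} J.~Rickard, \emph{Morita theory for derived categories}, J. London Math. Soc. \textbf{39} (1989).
\bibitem{Sa} M.~Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. \textbf{88} (1987).
\bibitem{We1} B.~Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\bibitem{We2} B.~Webster, \emph{Coherent sheaves and quantum Coulomb branches I: tilting bundles from integrable systems}, arXiv:1905.04623.
\bibitem{We3} B.~Webster, \emph{Coherent sheaves and quantum Coulomb branches II: quiver gauge theories and knot homology}, arXiv:2211.02099.
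\bibitem{We4} B.~Webster, \emph{Weighted Khovanov--Lauda--Rouquier algebras}, arXiv:1209.2463.
\end{thebibliography}

\end{document}
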